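\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\title[Monotone potentials at all couplings and all phases]{Localization at all couplings and all phases for quasiperiodic operators with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

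\begin{document}

\begin{abstract}
We prove that 1D quasiperiodic operators with Lipschitz monotone potentials have uniformly positive Lyapunov exponent at every coupling and every irrational frequency, with a lower bound of optimal form. For Diophantine frequencies, this gives Anderson localization at every phase, with no continuity or integrability assumptions on the potential.
\end{abstract}
\maketitle

\section{Introduction and main results}
We study the operators
\begin{equation}\label{h_def}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+f(x+n\alpha)\psi(n)
\end{equation}
on $\ell^2(\Z)$, where $\alpha\in(0,1)$ is irrational and $f\colon\R\setminus\Z\to\R$ is $1$-periodic and non-decreasing on $(0,1)$. If $f(0+)$ is finite, we set $f(0)=f(0+)$ and call every phase $x\in\R$ {\it admissible}. Otherwise, the admissible phases are $x\notin\Z+\alpha\Z$. Kachkovskiy \cite{Kach} considered the class $\F(\gamma)$ given by three conditions:
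\begin{enumerate}
\item[$(\F_1)$] $f$ is continuous on $(0,1)$, with $f(0+)=-\infty$ and $f(1-)=+\infty$;
\item[$(\F_2)$] $f(y)-f(x)\ge\gamma(y-x)$ for $0<x<y<1$, where $\gamma>0$ (Lipschitz monotonicity);
\item[$(\F_3)$] $\log(1+|f|)\in L^1(0,1)$.
\end{enumerate}

The prototype is the Maryland model \cite{Simon}, whose meromorphic relatives were treated perturbatively in \cite{BLS}. The main theorem of \cite{Kach}, which followed the work of Jitomirskaya and Kachkovskiy \cite{JK1} on bounded $f$, gives Anderson localization for $f\in\F(\gamma)$, Diophantine $\alpha$ and almost every $x$. It covers every $x$ if $\gamma>2e$. The arithmetic condition has since been made sharp. Let $p_k/q_k$ be the continued fraction approximants of $\alpha$, let $\beta(\alpha)=\limsup q_k^{-1}\log q_{k+1}$, and let $L(E)$ be the Lyapunov exponent. By \cite[Theorem 1.1]{JK2}, under $(\F_2)$ and $(\F_3)$, the spectrum of every $H(x)$ in the set $\{E\colon L(E)>\beta(\alpha)\}$ is pure point, with exponentially decaying eigenfunctions. Jitomirskaya, Levi and Stoiber \cite[Theorem 1.1 and Remark 1.2]{JLS} proved the same for all bounded non-constant monotone $f\in C^1[0,1)$. Cao \cite{Cao} removed $(\F_3)$, and allowed long-range hopping, at large coupling.

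At small coupling, these works rely on the fact that $L(E)>0$ for {\it almost every} $E$, which comes from Kotani theory \cite{DK,SS}. They say nothing about the possible zeros of $L$, and for this reason they have to exclude an unspecified set of phases. Whether $L$ is uniformly positive was asked in \cite[Section 1]{Kach}, and the same obstacle is pointed out in \cite[Section 1]{JLS}. We show that there are no exceptional energies and no exceptional phases.

\begin{theorem}\label{main}
Suppose $f$ satisfies $(\F_2)$ for some $\gamma>0$, and $\beta(\alpha)=0$ (for example, $\alpha$ is Diophantine). Then, for every admissible $x$, the operator \eqref{h_def} has pure point spectrum and exponentially decaying eigenfunctions. If $(\F_3)$ fails, it suffices to assume $\beta(\alpha)<\infty$.
\end{theorem}

The main ingredient is the following bound. If $(\F_3)$ fails, we put $L\equiv+\infty$.

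\begin{theorem}\label{th_lower}
There is an absolute constant $C$ such that, for every irrational $\alpha$, every $\gamma\in(0,1]$ and every $f$ satisfying $(\F_2)$,
$$
L(E)>\frac{1}{q_{\lceil C\gamma^{-2}\rceil}}\quad\text{for all }E\in\R.
$$
\end{theorem}

Up to the value of $C$, this cannot be improved at any frequency.

\begin{theorem}\label{th_upper}
There is an absolute constant $c>0$ such that, for every irrational $\alpha$ and every $\gamma\in(0,1]$, the sawtooth potential $f(x)=\gamma\{x\}$ has an energy $E$ with
$$
L(E)\le\frac{1}{q_{\lfloor c\gamma^{-2}\rfloor}}.
$$
\end{theorem}

Uniform positivity without a rate needs much less than $(\F_2)$.

\begin{theorem}\label{th_general}
Let $\alpha$ be irrational, and let $f$ be non-decreasing on $(0,1)$. Then $\inf_{E\in\R}L(E)>0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ is strictly increasing, and $f'>0$ on a set of positive measure;
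\item[(b)] $f$ is Lipschitz monotone on some subinterval of $(0,1)$, and no two discontinuity points of $f$ on $\R/\Z$ (including $0$) lie on the same orbit of $x\mapsto x+\alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}
For almost every $\alpha$, and for all $\alpha$ of bounded type, $\log q_k$ is comparable to $k$ for large $k$. For these frequencies and small $\gamma$, the sawtooth potential satisfies
$$
e^{-C(\alpha)/\gamma^2}\le\inf_E L(E)\le e^{-c(\alpha)/\gamma^2}.
$$
Theorem \ref{th_lower} is also optimal within $\F(\gamma)$: take $\gamma\{x\}-\eta\cot\pi x$, and use upper semicontinuity of $L(E)$ as $\eta\to0+$.
\end{remark}

\begin{remark}
Combined with the results quoted above, Theorem \ref{th_lower} extends Theorem \ref{main} to $\beta(\alpha)\le1/q_{\lceil C\gamma^{-2}\rceil}$. Similarly, Theorem \ref{th_general}(b) gives localization at every phase for all bounded non-constant monotone $f\in C^1[0,1)$, if $\beta(\alpha)=0$. The proofs of the four theorems do not depend on those results.
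\end{remark}

\begin{remark}
Theorem \ref{th_general} becomes false if one drops the condition on $f'$ in (a), or the condition on the discontinuities in (b). See Remarks \ref{rem_generic} and \ref{rem_example}.
\end{remark}

{\noindent\bf Structure of the paper.} Section 2 fixes the notation. In Section 3, we consider the quadratic form $\sum_{0\le j<n}\psi(j)^2$ on the plane of solutions of $H(x)\psi=E\psi$. If $L(E)\le1/n$, then its determinant is typically $O(n^2/\gamma^2)$. On the other hand, the normalized determinant increases from scale $n$ to scale $2n$, unless the mass of every solution is spread evenly over the box. Section 4 contains the main new step, which shows that the mass cannot be spread evenly. If it were, the box eigenvalues near $E$ would be equally spaced. A small shift of the phase would then move a definite proportion of them across $E$, which is impossible because the shift preserves the density of states. Theorem \ref{th_lower} follows in Section 5 by counting scales, and Theorem \ref{main} is proved in Section 6. Section 7, which is independent of Sections 3--6, proves Theorem \ref{th_upper} by renormalization. Section 8 contains the proof of Theorem \ref{th_general}.

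Several of the tools have earlier sources. The determinant of the above form appears in subordinacy theory \cite{KKL}. Theorem \ref{th_gram} is a finite-scale relative of the Kotani--Deift--Simon inequalities \cite{DS}, combined with the Wegner bound of \cite{JK1,Kach}. Letting the phase play the part of the energy is the theme of \cite{AK}. Equal spacing of eigenvalues is derived from averages of squared solutions in \cite{ALS}, and our Pr\"ufer variables are those of \cite{KRS}.

\section{Preliminaries from spectral theory and arithmetic}
The letters $c,C$ denote positive absolute constants, and $\|y\|=\dist(y,\Z)$ for $y\in\R$. Integrals in $x$ are taken over $(0,1)$. For an interval $I\subset\Z$, let $H_I(x)$ be the Dirichlet restriction of $H(x)$ to $I$. We write $H_n=H_{[0,n)}$, $P_I(x,E)=\det(E-H_I(x))$ and $P_n=P_{[0,n)}$, with $P_\varnothing=1$. The transfer matrices are
\begin{equation}\label{m_def}
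M_n(x,E)=\prod_{j=n-1}^{0}\begin{pmatrix}E-f(x+j\alpha)&-1\\1&0\end{pmatrix}
=\begin{pmatrix}P_n(x,E)&-P_{n-1}(x+\alpha,E)\\P_{n-1}(x,E)&-P_{n-2}(x+\alpha,E)\end{pmatrix}.
\end{equation}
Under $(\F_3)$,
$$
L(E)=\lim_{n\to\infty}\frac1n\int\log\|M_n(x,E)\|\,dx=\inf_n\frac1n\int\log\|M_n(x,E)\|\,dx
$$
is finite and upper semicontinuous, and $\frac1n\log\|M_n(x,E)\|\to L(E)$ for a.e. $x$. Let $N_n(x,E)$ be the number of eigenvalues of $H_n(x)$ in $(-\infty,E]$, and let $N(E)=\lim\frac1n\int N_n(x,E)\,dx$. The Thouless formula \cite{PF} states that
\begin{equation}\label{thouless}
L(E)=\int_\R\log|E-E'|\,dN(E').
\end{equation}
If $(\F_3)$ fails, then $\int\log(1+|E'|)\,dN(E')=+\infty$, because $N(E)$ lies between the measures of the sets $\{f\le E\pm2\}$.

We will use Sturm's oscillation theorem \cite[Chapter 4]{Teschl} in the following form. Let $\psi$ solve $H\psi=E\psi$ with $\psi(a)=0$, $\psi(a+1)=1$. Then the number of eigenvalues of $H_{(a,b)}$ in $[E,\infty)$ equals the number of $j\in(a,b)$ such that $\psi(j+1)=0$ or $\psi(j)\psi(j+1)<0$.

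Let $a_k$ be the partial quotients of $\alpha$, and let $\delta_k=q_k\alpha-p_k$, so that $q_{-1}=0$, $q_0=1$, $\delta_{-1}=-1$, $\delta_0=\alpha$. The signs of $\delta_k$ alternate, and for $k\ge0$
\begin{gather}
q_{k+1}=a_{k+1}q_k+q_{k-1},\quad|\delta_{k-1}|=a_{k+1}|\delta_k|+|\delta_{k+1}|,\quad q_k|\delta_{k-1}|+q_{k-1}|\delta_k|=1,\label{cf1}\\
q_{k+2}\ge2q_k,\quad\frac1{2q_k}<|\delta_{k-1}|\le\frac1{q_k},\quad\|j\alpha\|\ge|\delta_{k-1}|\ \text{ for }0<j<q_k.\label{cf2}
\end{gather}
By the three distance theorem, for $k\ge2$, any $q_k$ consecutive points of an orbit cut the circle into arcs shorter than $2/q_k$, and any $2q_k$ consecutive points cut it into arcs of length at most $|\delta_{k-1}|$.

A measurable $1$-periodic function $w\colon\R\to[0,1]$ will be called a {\it weight} for $f$ if
$$
|f(y)-f(x)|\ge w(x)|y-x|\quad\text{for all }x,y\in(0,1).
$$
Under $(\F_2)$ with $\gamma\le1$, one can take $w\equiv\gamma$. Other weights are needed only in Section 8. For $s>0$, call $j$ a {\it jump site} of the pair $(x,x+s)$ if $\lfloor x+s+j\alpha\rfloor>\lfloor x+j\alpha\rfloor$. At all other sites,
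\begin{equation}\label{shift}
f(x+s+j\alpha)-f(x+j\alpha)\ge s\max\{w(x+j\alpha),w(x+s+j\alpha)\},
\end{equation}
provided $x,x+s\notin\Z+\alpha\Z$. The number of jump sites in $[0,n)$ is at most
$$
r_n(x,s)=\sum_{j=0}^{n-1}\bigl(\lfloor x+s+j\alpha\rfloor-\lfloor x+j\alpha\rfloor\bigr),\quad\text{and}\quad\int r_n(x,s)\,dx=ns.
$$
In particular, under $(\F_2)$ the min-max principle gives, for all admissible $x$ and $x+s$,
\begin{equation}\label{count_shift}
N_n(x+s,E+\gamma s)\le N_n(x,E)+r_n(x,s).
\end{equation}
Integrating in $x$, we recover the bound $|N(E)-N(E')|\le\gamma^{-1}|E-E'|$ of \cite{Kach}.

\section{Gram determinants and the Lyapunov exponent}
Fix $E\in\R$ and a measurable $1$-periodic function $w\colon\R\to[0,1]$, and write $w_j=w(x+j\alpha)$. On the real solutions of $H(x)\psi=E\psi$, consider the quadratic forms
$$
Q_I(\psi)=\sum_{j\in I}w_j\psi(j)^2,\quad\text{and let}\quad D_n(x)=\sqrt{\det Q_{[0,n)}}.
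$$
The determinant is computed in the coordinates $(\psi(j),\psi(j-1))$, and does not depend on $j$. Minkowski's determinant inequality and the Cauchy--Binet formula give
\begin{gather}
D_{n+m}(x)\ge D_n(x)+D_m(x+n\alpha),\label{superadd}\\
D_n(x)^2=\sum_{0\le i<j<n}w_iw_j|P_{(i,j)}(x,E)|^2.\label{binet}
\end{gather}

\begin{theorem}\label{th_gram}
Suppose $f$ satisfies $(\F_3)$, and $w$ is a weight for $f$. Then, for all $E\in\R$, $n\ge1$ and $t>0$,
$$
\int\arsinh(tD_n(x))\,dx\le n\bigl(L(E)+4\pi t\bigr).
$$
\end{theorem}

\begin{proof}
The left hand side is lower semicontinuous in $E$ by Fatou's lemma, and the right hand side is upper semicontinuous. We may therefore discard countably many energies and assume that $P_m(x,E)\ne0$ for all $m$ and a.e. $x$. Let $\widetilde M_m(x)$ be the transfer matrices of the complex potential $f-itw$ at the energy $E$. We estimate them from both sides.

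{\it Upper bound.} Let $A(x)=H_m(x)-E$, $W=\diag(w_0,\dots,w_{m-1})$, and $p(z)=\det(A(x)-zW)$. If $A(x)v=zWv$ with $v\ne0$, then $\langle Wv,v\rangle>0$, since $A(x)$ is invertible. Hence the roots of $p$ are real, and the eigenvalues of $A(x)-zW$ cross zero with negative speed as $z\in\R$ increases. The number of roots in $[-s,s)$ is thus
$$
\nu(s)=n_-(A(x)-sW)-n_-(A(x)+sW),
$$
where $n_-$ counts the negative eigenvalues. By \eqref{shift} and the min-max principle,
$$
\nu(s)\le n_-(A(x-s))-n_-(A(x+s))+r_m(x-s,s)+r_m(x,s),
$$
so that $\int\nu(s)\,dx\le2ms$. Consequently, the non-negative quantity
\begin{equation}\label{ratio}
\log\left|\frac{p(it)}{p(0)}\right|=\sum_{p(z)=0}\frac12\log\Bigl(1+\frac{t^2}{z^2}\Bigr)=\int_0^\infty\frac{t^2\,\nu(s)}{s(s^2+t^2)}\,ds
\end{equation}
has integral in $x$ at most $\pi mt$. Applying this to the four entries of \eqref{m_def}, we get
\begin{equation}\label{complex_upper}
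\int\log\|\widetilde M_m(x)\|\,dx\le\int\log\|M_m(x,E)\|\,dx+4\pi mt+C.
\end{equation}

{\it Lower bound.} On the complex solutions $u$ of the perturbed equation, consider the Hermitian forms
$$
\mathcal J_j(u)=\im\bigl(u(j)\overline{u(j-1)}\bigr),\qquad\widetilde Q(u)=\sum_{j=0}^{n-1}w_j|u(j)|^2.
$$
We have $\det\mathcal J_j=-1/4$, and the equation gives $\mathcal J_n-\mathcal J_0=t\widetilde Q$. Formula \eqref{binet} holds for $\det\widetilde Q$ with the perturbed determinants. Since $|p(it)|\ge|p(0)|$, it shows that $\det\widetilde Q\ge D_n(x)^2$.

If $\widetilde Q$ is positive definite, diagonalize it simultaneously with $\mathcal J_0$, in such a way that $\mathcal J_0=\frac12\diag(1,-1)$. This change of coordinates preserves determinants. Hence $\mathcal J_n=\frac12\diag(\lambda,-\lambda^{-1})\ge\lambda\mathcal J_0$ for some $\lambda>1$, and
$$
t^2\det\widetilde Q=\tfrac14(\lambda-1)(1-\lambda^{-1})=\sinh^2\bigl(\tfrac12\log\lambda\bigr).
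$$
It follows that $\mathcal J_n(u)\ge e^{2\arsinh(tD_n(x))}\mathcal J_0(u)$ whenever $\mathcal J_0(u)>0$. This is also true if $\widetilde Q$ is degenerate, since then $D_n(x)=0$. Take $u(0)=1$, $u(-1)=-i$, so that $\mathcal J_0(u)=1$ and $\mathcal J_m(u)\le\|\widetilde M_m(x)\|^2$. Iterating over $l$ consecutive blocks, we obtain
$$
\sum_{j=0}^{l-1}\arsinh\bigl(tD_n(x+jn\alpha)\bigr)\le\log\|\widetilde M_{ln}(x)\|.
$$
It remains to integrate, apply \eqref{complex_upper}, divide by $l$, and let $l\to\infty$.
\end{proof}

To measure how evenly the mass of solutions is spread, let $\ep_n(x)$ be the least $\ep$ such that
$$
\Bigl|Q_{[0,m)}(\psi)-\frac mnQ_{[0,n)}(\psi)\Bigr|\le\ep\,Q_{[0,n)}(\psi)\quad\text{for all }\psi\text{ and all }0\le m\le n.
$$
If $D_n(x)=0$, we set $\ep_n(x)=1$ instead. In all cases, $\ep_n\le1$. We write $D_n[w]$ and $\ep_n[w]$ when $w$ needs to be specified.

\begin{lemma}\label{dyadic}
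Assume $(\F_2)$ with $\gamma\le1$ and $(\F_3)$, and let $w\equiv\gamma$. For $j\ge1$, put
$$
\ell_j=\int\log\bigl(2^{-j}D_{2^j}(x)\bigr)\,dx,\qquad e_j=\int\ep_{2^j}(x)^2\,dx.
$$
Then $\log(\gamma/2)=\ell_1\le\ell_2\le\dots$, and $e_{j+1}\le\frac34e_j+12(\ell_{j+1}-\ell_j)$.
\end{lemma}

\begin{proof}
We have $D_2=\gamma$, so all $\ell_j$ are finite by \eqref{superadd} and Theorem \ref{th_gram}. Let $n=2^j$. In coordinates where $Q_{[0,2n)}$ is the identity matrix, write $Q_{[0,n)}=\frac12(1+X)$ and $Q_{[n,2n)}=\frac12(1-X)$. Then
$$
4D_n(x)D_n(x+n\alpha)=D_{2n}(x)^2\sqrt{\det(1-X^2)},
$$
and therefore
$$
\ell_{j+1}-\ell_j=-\frac14\int\log\det(1-X^2)\,dx\ge\frac14\int\|X\|^2\,dx.
$$
For $m\le n$, the matrix $Q_{[0,m)}-\frac m{2n}=\bigl(Q_{[0,m)}-\frac mnQ_{[0,n)}\bigr)+\frac m{2n}X$ has norm at most $\frac12\ep_n(x)+\|X\|$. For $m>n$, argue in the same way with $Q_{[m,2n)}$. Thus
$$
\ep_{2n}(x)\le\tfrac12\max\{\ep_n(x),\ep_n(x+n\alpha)\}+\|X\|.
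$$
Square this, using $(a+b)^2\le\frac32a^2+3b^2$, and integrate.
\end{proof}

\section{Box eigenvalues between two jumps}
The goal of this section is to bound $\ep_n$ from below.

\begin{theorem}\label{th_key}
Let $w$ be a weight for $f$. Let $k\ge2$, $\delta=|\delta_{k-1}|$, and let $n$ be even, with $4q_k\le n<8q_k$. Then, at every energy,
$$
\int\min\{D_n[w]/n,1\}\,dx\le C\int\bigl(\ep_n[w]+\ep_n[w(\cdot-\delta)]\bigr)\,dx.
$$
\end{theorem}

The three lemmas below concern an arbitrary real potential $V$ on $\Z$ and arbitrary numbers $w_j\ge0$. A {\it frame} is a complex solution of $Hu=Eu$ with $\im\bigl(u(j+1)\overline{u(j)}\bigr)=1$. Its {\it angles} $\varphi_j$ are given by
$$
u(j)=|u(j)|e^{i\varphi_j},\qquad0<\varphi_{j+1}-\varphi_j<\pi.
$$
The real solutions are $\im(\zeta u)$, $\zeta\in\C$, and
$$
Q_I(\im\zeta u)=S_I|\zeta|^2-\re(B_I\zeta^2),\qquad S_I=\frac12\sum_{j\in I}w_j|u(j)|^2,\quad B_I=\frac12\sum_{j\in I}w_ju(j)^2.
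$$
Let $\Lambda$ be an interval of $n$ sites, and let $D,\ep$ be the quantities of Section 3 for this interval. If $D>0$, there is a frame with $B_\Lambda=0$ and $S_\Lambda=D$, which we call {\it adapted} to $\Lambda$. It satisfies
\begin{equation}\label{adapted}
\Bigl|S_I-\frac{|I|}nD\Bigr|+|B_I|\le2\ep D\quad\text{for all intervals }I\subset\Lambda.
\end{equation}
If $D=0$, every frame is considered adapted.

\begin{lemma}\label{clock}
Let $I=(a,b)$, and let $u$ be a frame. There is a continuous function $\Phi\colon\R\to\R$ such that $\Phi(0)=\varphi_b-\varphi_a$, and $\lfloor\Phi(s)/\pi\rfloor$ is the number of eigenvalues of $H_I+s\diag(w_j)$ in $[E,\infty)$. If $u$ is adapted to $\Lambda\supset I$ and $D>0$, then
$$
|\Phi(s)-\Phi(0)-sS_I|\le2\ep|s|D\,(1+4|s|D).
$$
\end{lemma}

\begin{proof}
Let $\psi$ be the solution for the potential $V+sw$ with $\psi(a)=0$, $\psi(a+1)=1$. Define $\zeta_j$ by requiring that $\psi=\im(\zeta_ju)$ at the sites $j-1$ and $j$. Then
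$$
\zeta_{a+1}=\overline{u(a)},\qquad\zeta_{j+1}=\zeta_j-sw_j\psi(j)\overline{u(j)}.
$$
Interpolate linearly to a path $\zeta(\tau)$, $a+1\le\tau\le b$. On $[j,j+1]$ we have $\im(\zeta(\tau)u(j))=\psi(j)$, and $\zeta$ is constant there if $\psi(j)=0$. So the path avoids $0$. Its argument $\theta(\tau)$, normalized by $\theta(a+1)=-\varphi_a$, satisfies
$$
\frac{d\theta}{d\tau}=sw_j|u(j)|^2\sin^2(\theta+\varphi_j)=\frac s2\,w_j\Bigl(|u(j)|^2-\re\bigl(u(j)^2e^{2i\theta}\bigr)\Bigr),\quad j<\tau<j+1.
$$
Put $\Phi(s)=\theta(b)+\varphi_b$. The integer $\lfloor(\theta(\tau)+\varphi_j)/\pi\rfloor$ is constant on $[j,j+1]$. When $\varphi_j$ is replaced by $\varphi_{j+1}$ at $\tau=j+1$, this integer increases by one if $\psi(j+1)=0$ or $\psi(j)\psi(j+1)<0$, and is unchanged otherwise. The first claim now follows from Sturm's theorem.

Let $B(\tau)$ be the linear interpolation of $j\mapsto B_{(a,j)}$. Then
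$$
\Phi(s)-\Phi(0)-sS_I=-s\re\int_{a+1}^be^{2i\theta}\,dB.
$$
Integrate by parts, using $|B|\le2\ep D$ and $\int|d\theta|\le2|s|S_I\le2|s|D$.
\end{proof}

Sturm's theorem compares the angles of two ordered potentials only up to an error $\pi$. The next lemma makes this error small.

\begin{lemma}\label{comparison}
Let $I=(a,b)\subset\Lambda$, $|I|\ge n/16$, $\delta>0$, and suppose $V'\ge V+\delta w$ on $I$. Mark by primes the objects built from $V'$ and the same $w_j$. If $u,u'$ are adapted to $\Lambda$, then
$$
(\varphi'_b-\varphi'_a)-(\varphi_b-\varphi_a)\ge\tfrac1{32}\min\{\delta D,1\}-C(\ep+\ep').
$$
\end{lemma}

\begin{proof}
By Lemma \ref{clock} and the min-max principle,
\begin{equation}\label{floors}
\lfloor\Phi'(s)/\pi\rfloor\ge\lfloor\Phi(s+h)/\pi\rfloor\quad\text{for all }s\in\R,\ 0\le h\le\delta.
\end{equation}
In particular, $\Phi'(0)-\Phi(0)>-\pi$. We may therefore assume that $\ep+\ep'$ is less than a small absolute constant. Then $D,D'>0$, and \eqref{adapted} gives $S_I\ge D/32$ and $S'_I\ge D'/32$. Let
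$$
S=\max\{S_I,S_I'\},\quad h=\min\{\delta,1/S\},\quad F(s)=\Phi(s+h),\quad G(s)=\Phi'(s).
$$
By Lemma \ref{clock}, for $|s|\le5/S$ the functions $F$ and $G$ are within $C(\ep+\ep')$ of
$$
F_0(s)=\Phi(0)+(s+h)S_I\quad\text{and}\quad G_0(s)=\Phi'(0)+sS'_I.
$$
So one of $F,G$ increases by more than $\pi$ on each of the intervals $[-5/S,-1/S]$ and $[0,4/S]$.

Each of these intervals contains a point where $G\ge F$. Indeed, suppose $G<F$ on an interval. By \eqref{floors}, $F$ does not take values in $\pi\Z$ there. So $F$ stays in some $(m\pi,(m+1)\pi)$, and $G$ stays in $[m\pi,(m+1)\pi)$. Then neither function can increase by $\pi$.

Thus $G_0-F_0\ge-C(\ep+\ep')$ at a point of each interval. Since $G_0-F_0$ is affine, the same holds at $s=0$ and at $s=-h$. These two inequalities give
$$
\Phi'(0)-\Phi(0)\ge hS-C(\ep+\ep'),
$$
and $hS=\min\{\delta S,1\}\ge\frac1{32}\min\{\delta D,1\}$.
\end{proof}

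\begin{lemma}\label{change}
Let $u$ and $\tilde u$ be frames for the same potential, adapted to $\Lambda$ and $\Lambda+n/2$ respectively. Then, for all integers $a<b$,
$$
|(\tilde\varphi_b-\tilde\varphi_a)-(\varphi_b-\varphi_a)|\le C(\ep+\tilde\ep).
$$
\end{lemma}

\begin{proof}
By Lemma \ref{clock}, the left hand side is less than $\pi$, so we may again assume that $\ep+\tilde\ep$ is small. On the overlap of the two intervals, \eqref{adapted} gives $|B|\le8\ep S$ and $|\tilde B|\le8\tilde\ep\tilde S$. Write $\tilde u=\xi u+\eta\overline u$, where $|\xi|^2-|\eta|^2=1$. Then
$$
\tilde B=\xi^2B+2\xi\eta S+\eta^2\overline B,\qquad\tilde S\le4|\xi|^2S,
$$
whence $|\eta/\xi|\le16(\ep+\tilde\ep)$. The map $\chi(\varphi)=\varphi+\arg(1+\frac\eta\xi e^{-2i\varphi})$ is increasing and commutes with the translation by $\pi$. Hence $\tilde\varphi_j-\chi(\varphi_j)$ does not depend on $j$, and the claim follows.
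\end{proof}

\begin{proof}[Proof of Theorem \ref{th_key}]
Let $V_j=f(x+j\alpha)$, $V'_j=f(x+\delta+j\alpha)$ and $w_j=w(x+j\alpha)$. Let $j_0<j_1<\dots$ be the non-negative jump sites of $(x,x+\delta)$. These are the times of visits to a half-open arc of length $\delta$. By Section 2,
$$
j_0<2q_k,\qquad q_k\le j_{i+1}-j_i\le2q_k\le n/2.
$$
Each interval $I_i=(j_i,j_{i+1})$ has at least $q_k-1\ge n/16$ sites, and $V'\ge V+\delta w$ on it by \eqref{shift}.

Let $\Lambda_m=[mn/2,mn/2+n)$ and $m(i)=\lfloor2j_i/n\rfloor$. Then $I_i\subset\Lambda_{m(i)}$, and $m(i)$ takes every value $m\ge0$ at least once and at most four times. For each $m$, choose a frame for $V$ adapted to $\Lambda_m$, with angles $\varphi^m_j$ normalized by $\varphi^m_{j_0}=0$. Denote the parameters of $\Lambda_m$ by $D^{(m)}$ and $\ep^{(m)}$.

Fix a large integer $l$, and let $j_r$ be the first jump site with $j_r\ge ln/2$. Let $\mathcal N(x)$ be the number of eigenvalues of $H_{ln/2}(x)$ in $[E,\infty)$. The sum below telescopes, except at the places where $m(i)$ changes, and there we use Lemma \ref{change}:
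$$
\sum_{i<r}\bigl(\varphi^{m(i)}_{j_{i+1}}-\varphi^{m(i)}_{j_i}\bigr)=\varphi^{l-1}_{j_r}+O\Bigl(\sum_{m<l}\ep^{(m)}\Bigr)=\pi\mathcal N(x)+O\Bigl(n+\sum_{m<l}\ep^{(m)}\Bigr).
$$
The last equality follows from Lemma \ref{clock} for $(j_0,j_r)$, an interval that differs from $[0,ln/2)$ by $O(n)$ sites. The same formula holds for $V'$. Subtracting, and applying Lemma \ref{comparison} to each $I_i$, we get
$$
\pi\bigl(\mathcal N(x+\delta)-\mathcal N(x)\bigr)\ge\sum_{m<l}\Bigl(\tfrac1{32}\min\{\delta D^{(m)},1\}-C\bigl(\ep^{(m)}+\ep'^{(m)}\bigr)\Bigr)-Cn.
$$
The left hand side has zero integral in $x$. The functions $D^{(m)}$, $\ep^{(m)}$, $\ep'^{(m)}$ of $x$ are translates of $D_n[w]$, $\ep_n[w]$, $\ep_n[w(\cdot-\delta)]$. Integrate, divide by $l$, let $l\to\infty$, and note that $\delta\ge1/n$.
\end{proof}

\section{Proof of Theorem \ref{th_lower}}
We may assume $(\F_3)$. Take $w\equiv\gamma$, and use the notation of Lemma \ref{dyadic}. Suppose that $L(E)\le1/q_K$ for some $K\ge2$. We need to show that $K\le C\gamma^{-2}$.

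Call $j$ {\it good} if $4q_k\le2^j<8q_k$ for some $2\le k\le K$. Since $q_{k+2}\ge2q_k$, there are at least $(K-1)/2$ good indices. Let $j$ be good, and $n=2^j$. Theorem \ref{th_gram} with $t=1/n$ gives
$$
\int\log^+(D_n/n)\,dx\le8+4\pi<21.
$$
By Jensen's inequality, $\int\min\{D_n/n,1\}\,dx\ge\exp(\ell_j-21)$. Theorem \ref{th_key} and the Cauchy--Schwarz inequality now imply
\begin{equation}\label{good_lower}
e_j\ge c\exp(2\ell_j)\quad\text{for all good }j.
\end{equation}

For $i=0,1,\dots$, let $G_i=\{j\colon i\le\ell_j-\ell_1<i+1\}$. This is a set of consecutive integers, along which $\ell_j$ increases by at most $1$. Since $e_j\le1$, summation of the inequality of Lemma \ref{dyadic} gives $\sum_{j\in G_i}e_j\le4(1+12)$. By \eqref{good_lower} and $\ell_1=\log(\gamma/2)$, the set $G_i$ contains at most $C\gamma^{-2}\exp(-2i)$ good indices. Summing over $i$, we obtain $K\le C\gamma^{-2}$.\qed

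\section{Proof of Theorem \ref{main}}
By Schnol's theorem, the spectral measures of $H(x)$ are carried by the energies that admit a non-trivial polynomially bounded solution. Since one can always decrease $\gamma$, Theorem \ref{main} follows from Theorem \ref{th_lower} and the next statement.

\begin{theorem}\label{th_decay}
Suppose $f$ satisfies $(\F_2)$, $x$ is admissible, and $2200\,\beta(\alpha)<L(E)\le+\infty$. Then every polynomially bounded solution of $H(x)\psi=E\psi$ decays exponentially.
\end{theorem}

Under $(\F_3)$, this is contained in \cite{JK2}. We follow the scheme of \cite{J,JK1,Kach}, and the next lemma is essentially taken from \cite{Kach,JK2}. The difference is in Lemma \ref{green}, which uses no upper bounds on transfer matrices and therefore allows $L=+\infty$. All phases in this section are admissible.

\begin{lemma}\label{counting}
Let $q=q_k\ge5$.
\begin{enumerate}
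\item $|N_q(x,E)-qN(E)|\le11$ for all $x,E$. Moreover, $\frac1nN_n(x,E)\to N(E)$ uniformly in $x$ and $E$.
\item Among any $q+1$ phases $x$ with $\dist(E,\sigma(H_q(x)))<\eta$, there are two at distance at most $2\eta/\gamma$ in $\R/\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $x,y$, choose $0\le m<q$ with $y+m\alpha=x+h$ modulo $1$, where $1/q\le h\le3/q$. Cutting a bond changes a counting function by at most $1$. After at most one cut each, $H_q(y)$ and $H_q(x)$ become
$$
H_{q-m}(y+m\alpha)\oplus H_m(y)\quad\text{and}\quad H_{q-m}(x)\oplus H_m(x+(q-m)\alpha).
$$
The phases in the first operator exceed those in the second by $h$ or $h-\delta_k$, and both numbers lie in $(0,4/q)$. By \eqref{cf2}, there are at most $8$ jump sites. Hence $N_q(y,E)\le N_q(x,E)+10$ for all $x,y$. Cutting a long box into blocks of length $q$, we get $|N_n(y,E)-\frac nqN_q(x,E)|\le11n/q+Cq$, which implies both claims.

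(2) Let $g(x,E)=\sum_{j=0}^{q-1}\lfloor x+j\alpha\rfloor-N_q(x,E)$. By \eqref{count_shift}, this integer is non-decreasing in $x$, and it grows by $q$ over a period. If $\dist(E,\sigma(H_q(x)))<\eta$, $x_-\le x-\eta/\gamma$ and $x_+\ge x+\eta/\gamma$, then \eqref{count_shift} gives
$$
g(x_-,E)\le g(x,E+\eta)<g(x,E-\eta)\le g(x_+,E).
$$
So at most $q$ of the arcs $[x-\eta/\gamma,x+\eta/\gamma]$ can be disjoint.
\end{proof}

\begin{lemma}\label{green}
Let $0<\mu<L(E)$, let $q=q_k$ be sufficiently large, and put $\eta=e^{-\mu q/2200}$. Suppose $I=[a,b]$ has $q$ sites, $\dist(E,\sigma(H_I(x)))\ge\eta$, and $\min\{l-a,b-l\}\ge q/20$. Then every solution of $H(x)\psi=E\psi$ satisfies
\begin{equation}\label{regular}
|\psi(l)|\le e^{-\mu q/50}\max_{|j-l|\le q}|\psi(j)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\gamma\mu/(100\pi)$ and $z=E+it$. The function $\log|E'-z|$ of $E'\in\R$ is continuous and bounded below, and its integral against $dN$ exceeds $\mu$, by \eqref{thouless} and the comment after it. Truncating it from above and using Lemma \ref{counting}(1), we see that $|P_m(y,z)|\ge e^{\mu m}$ for all large $m$, uniformly in $y$.

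The number of eigenvalues of $H_I(x)$ within distance $s$ of $E$ is zero for $s<\eta$, and is always at most $2qs/\gamma+22$. As in \eqref{ratio}, omitting $x$ from the notation,
$$
\log|P_I(z)/P_I(E)|\le\pi tq/\gamma+11\log(1+t^2/\eta^2)\le\mu q/50+11\log(1+t^2).
$$
By Cramer's rule, $|P_{[a,l)}(z)P_{(l,b]}(z)/P_I(z)|=|(H_I-z)^{-1}(l,l)|\le1/t$. Therefore,
$$
|(H_I-E)^{-1}(l,a)|=\frac{|P_{(l,b]}(E)|}{|P_I(E)|}\le\frac{|P_{(l,b]}(z)|}{|P_I(E)|}\le\frac{|P_I(z)/P_I(E)|}{t\,|P_{[a,l)}(z)|}\le\frac12e^{-\mu q/50}
$$
for large $q$. The same bound holds for the entry $(l,b)$. It remains to use
$$
\psi(l)=-(H_I-E)^{-1}(l,a)\,\psi(a-1)-(H_I-E)^{-1}(l,b)\,\psi(b+1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_decay}]
Fix $\mu$ with $2200\beta(\alpha)<\mu<L(E)$. After a translation, we may assume $\psi(0)\ne0$. Then \eqref{regular} fails at $l=0$ for all large $q=q_k$. We claim that, for large $k$, it holds whenever $q_k/8\le|l|\le q_{k+1}/3$.

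The left endpoints $a$ allowed in Lemma \ref{green} form a set $\mathcal A+l$, where $\mathcal A$ is an interval of at least $0.9q-2$ integers. If \eqref{regular} fails at $l$, then $\dist(E,\sigma(H_q(x+a\alpha)))<\eta$ for all $a\in\mathcal A\cup(\mathcal A+l)$. This union has at least $q+1$ points. It is either an interval, or has diameter less than $2|l|$. In both cases, it contains $q+1$ points at mutual distances less than $q_{k+1}$. By \eqref{cf2}, the corresponding phases are separated by $1/(2q_{k+1})$, which exceeds $2\eta/\gamma$ for large $k$. This contradicts Lemma \ref{counting}(2), and proves the claim.

Given $l$ with $|l|$ large, choose $k$ with $q_k/4\le|l|<q_{k+1}/4$. The claim applies to all sites within $|l|/3$ of $l$. Iterating \eqref{regular} $\lfloor|l|/(3q_k)\rfloor+1$ times, we obtain
$$
|\psi(l)|\le e^{-\mu|l|/150}\max_{|j|\le6|l|}|\psi(j)|.\qedhere
$$
\end{proof}

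\section{Proof of Theorem \ref{th_upper}}
Let $f(x)=\gamma\{x\}$. It suffices to consider small $\gamma$. Indeed, for the remaining values we can decrease $c$ so that $\lfloor c\gamma^{-2}\rfloor=0$, and use $L(0)\le\log2<1/q_0$. We will construct an energy at which the transfer matrices stay close to commuting rotations for $c\gamma^{-2}$ scales. Their angles will be kept away from $\pi\Z$ with the help of a classical property of lacunary sequences (see \cite{PS} for its history).

\begin{lemma}\label{lacunary}
Let $\kappa=2^{-21}$. There is $\theta_*\in(0,\pi)$ with $\dist(q_k\theta_*,\pi\Z)\ge3\kappa$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $R=2^{10}$. We construct nested closed intervals $J_i\subset[0,1]$ of length $R^{-i}$ on which $\|q_k\xi\|\ge\kappa$ for all $q_k<R^{i-1}$. Choose $J_1$ arbitrarily. At most $20$ denominators lie in $[R^{i-1},R^i)$. Each of them excludes from $J_i$ at most two relatively open intervals, of length at most $R^{-i-1}$. So at most $80$ of the $R$ equal parts of $J_i$ are affected, and any other part can serve as $J_{i+1}$. Take $\theta_*=\pi\xi$ with $\xi\in\bigcap J_i$.
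\end{proof}

Let $A_k(E)=M_{q_k}(\alpha,E)$. Let $Q_k(E)$ be the matrix of the form $\sum_{j=1}^{q_k}\psi(j)^2$ on the solutions of $H(0)\psi=E\psi$, in the coordinates $(\psi(1),\psi(0))$. In particular, $A_{-1}=1$ and $Q_{-1}=0$. By \eqref{cf2},
$$
\{(j+q_k)\alpha\}=\{j\alpha\}+\delta_k\quad\text{for }1\le j<q_{k+1},
$$
while for $j=q_{k+1}$ the two sides differ by $\pm1$. Writing $a=a_{k+1}$ and $E_m=E-m\gamma\delta_k$, we obtain
\begin{gather}
A_{k+1}(E)=A_{k-1}(E_a)A_k(E_{a-1})\cdots A_k(E_0),\quad k\ge0,\label{recursion}\\
A_{k-1}(E-\gamma\delta_k)A_k(E)=U^{\pm1}A_k(E-\gamma\delta_{k-1})A_{k-1}(E),\quad k\ge1,\label{commutation}
\end{gather}
where $U=\left(\begin{smallmatrix}1&\gamma\\0&1\end{smallmatrix}\right)$. Apart from the energy shifts, \eqref{recursion} is the Sturmian recursion of \cite{BIST}.

For $Z\in\mathrm{SL}(2,\R)$, working {\it in the basis} $Z$ means replacing transfer matrices $A$ by $Z^{-1}AZ$, and forms $Q$ by $Z^TQZ$. Let $R(\theta)$ be the rotation by $\theta$. We will use the following elementary fact.
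\begin{enumerate}
\item[$(*)$] If $\dist(\theta,\pi\Z)\ge\kappa$, then each $A\in\mathrm{SL}(2,\R)$ close to $R(\theta)$ is uniquely written as $GR(\theta')G^{-1}$, with $G>0$, $\det G=1$, and $\theta'$ close to $\theta$. Here $G$ and $\theta'$ are Lipschitz functions of $A$, uniformly in $\theta$.
\end{enumerate}

\begin{lemma}\label{induction}
There are absolute constants $T,c_1>0$ with the following property. For small $\gamma$, there are nested closed intervals $I_k$, $0\le k\le c_1\gamma^{-2}$, such that for $E\in I_k$:
\begin{enumerate}
\item $A_k(E)=Z_kR(\theta_k)Z_k^{-1}$, where $Z_k\in\mathrm{SL}(2,\R)$, $\theta_k$ is continuous in $E$, and $y_k=\theta_k-q_k\theta_*$ satisfies $|y_k|\le\kappa$;
\item $Z_{k-1}^{-1}Z_k$ is positive definite and has norm at most $2$;
\item $Z_k^TQ_k(E)Z_k=t_k+B_k$, where $\tr B_k=0$ and the scalar $t_k$ is at most $Tq_k$;
\item the function $u_k=|\delta_{k-1}|y_k+|\delta_k|y_{k-1}$ maps $I_k$ onto $[-\eta_k,\eta_k]$, where $\eta_k=\frac\kappa8\sum_{j\ge k}q_j^{-1}\le\frac{\kappa}{2q_k}$.
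\end{enumerate}
Here $Z_{-1}=Z_0$ and $\theta_{-1}=y_{-1}=0$.
\end{lemma}

\begin{proof}
For $k=0$, take $I_0=\{\gamma\alpha+2\cos\theta_0\colon|\theta_0-\theta_*|\le\eta_0\}$. Then $t_0=1/(2\sin\theta_0)\le1/\kappa$. Assume that (1)--(4) hold up to the index $k$. The constants in $O(\cdot)$ below depend only on $T$, and $\gamma$ is small depending on $T$. The value $T\ge1/\kappa$ will be chosen in Step 5, independently of these constants. The estimates obtained at earlier stages remain valid, as the intervals are nested.

{\it Step 1: energy shifts.} Let $0\le j\le k$, and work in the basis $Z_j$. Let $h_i$ be the matrix of the form $\psi(i)^2$ at the energy $E$, so that $\sum_{i=1}^{q_j}\|h_i\|=2t_j\le2Tq_j$. Variation of constants gives
$$
M_m(\alpha,E+s)=M_m(\alpha,E)\prod_{i=m}^1\bigl(1-sR(\pi/2)h_i\bigr),\quad m\le q_j.
$$
Hence, for $|s|\le\gamma/q_j$,
\begin{equation}\label{energy_shift}
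\partial_sA_j(E+s)=O(q_j),\quad A_j(E+s)=R(\theta_j)+O(\gamma),\quad Q_j(E+s)=Q_j(E)+O(\gamma q_j).
\end{equation}

{\it Step 2: consecutive bases are close.} We claim that, for $k\ge1$,
\begin{equation}\label{bases_close}
Z_{k-1}^{-1}Z_k=1+O(\gamma),\qquad Z_k^{-1}UZ_k=1+O(\gamma).
\end{equation}
Let $e^{h/2}=\|Z_{k-1}^{-1}Z_k\|\le2$, and let $\Gamma=A_{k-1}A_kA_{k-1}^{-1}A_k^{-1}$ at the energy $E$, in the basis $Z_k$. Then $\Gamma=1+O(h)$, and
$$
\tr\Gamma-2=-\det(A_{k-1}A_k-A_kA_{k-1})=4\sin^2\theta_{k-1}\sin^2\theta_k\sinh^2h\ge ch^2.
$$
By \eqref{commutation} and \eqref{energy_shift}, in this basis $U^{\pm1}=X\Gamma Y$, where $X,Y\in\mathrm{SL}(2,\R)$ are $1+O(\gamma)$. Since $\tr(YX)-2=-\det(YX-1)=O(\gamma^2)$, we have
$$
2=\tr(\Gamma YX)=\tr\Gamma+\tr(YX)-2+\tr\bigl((\Gamma-1)(YX-1)\bigr)=\tr\Gamma+O(\gamma^2+\gamma h).
$$
Thus $h=O(\gamma)$, and \eqref{bases_close} follows.

{\it Step 3: choice of $I_{k+1}$.} Work in the basis $Z_k$. Since $a|\delta_k|\le1/q_k$, \eqref{energy_shift} and $(*)$ give $A_k(E_m)=G_mR(\theta_{k,m})G_m^{-1}$ for $0\le m\le a$, where
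$$
G_m=1+O(\gamma),\qquad G_{m+1}^{-1}G_m=1+O(\gamma/a),\qquad\theta_{k,m}=\theta_k+O(\gamma).
$$
With $\sigma_m=\theta_{k,0}+\dots+\theta_{k,m-1}$, it follows that
\begin{equation}\label{partial}
A_k(E_{m-1})\cdots A_k(E_0)=R(\sigma_m)+O(\gamma),\quad0\le m\le a.
\end{equation}
Hence $A_{k+1}(E)=R(\tilde\theta)+O(\gamma)$, where $\tilde\theta=\sigma_a+\theta_{k-1}$ is continuous on $I_k$. On the closed set where $|\tilde\theta-q_{k+1}\theta_*|\le\kappa$, use $(*)$ to define $Z_{k+1}=Z_k(1+O(\gamma))$ and a continuous function $\theta_{k+1}=\tilde\theta+O(\gamma)$. Extend $\theta_{k+1}$ continuously to all of $I_k$, keeping the last estimate. Then $y_{k+1}=ay_k+y_{k-1}+O(a\gamma)$ on $I_k$.

Put $v_k=q_{k-1}y_k-q_ky_{k-1}$. From \eqref{cf1},
$$
u_{k+1}=u_k+O(\gamma/q_k),\quad v_{k+1}=-v_k+O(\gamma q_{k+1}),\quad y_{k+1}=q_{k+1}u_{k+1}+|\delta_{k+1}|v_{k+1}.
$$
Since $v_0=0$ and $\sum_{j\le k+1}q_j\le4q_{k+1}$, we have $v_{k+1}=O(\gamma q_{k+1})$. Since $\eta_k-\eta_{k+1}=\kappa/(8q_k)$, there is a closed interval $I_{k+1}\subset I_k$ which $u_{k+1}$ maps onto $[-\eta_{k+1},\eta_{k+1}]$. On this interval, $|y_{k+1}|\le\kappa/2+O(\gamma)$. In particular, $I_{k+1}$ lies in the closed set above. This proves (1), (2) and (4) for $k+1$.

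{\it Step 4: the traceless parts contract.} The form $Q_{k+1}$ is the sum of the forms of the $a+1$ blocks in \eqref{recursion}, pulled back by the products \eqref{partial}. Identify traceless symmetric matrices with complex numbers, so that the norm becomes the modulus, and $B\mapsto R(\theta)^TBR(\theta)$ becomes multiplication by $e^{2i\theta}$. By Steps 1--3,
\begin{equation}\label{b_recursion}
B_{k+1}=\sum_{m=0}^{a-1}e^{2i\sigma_m}B_k+e^{2i\sigma_a}B_{k-1}+O(\gamma q_{k+1}).
\end{equation}
Let $b_j=|B_j|/q_j$, $b_{-1}=0$, $\bar b_j=\max\{b_j,b_{j-1}\}$, and $\rho=1-\cos\kappa$. Note that $|1+e^{2i\theta}|\le2(1-\rho)$ if $\dist(\theta,\pi\Z)\ge\kappa$. As long as the indices do not exceed $k+1$, \eqref{b_recursion} has the following consequences.
\begin{itemize}
\item In all cases, $q_{j+1}b_{j+1}\le a_{j+1}q_jb_j+q_{j-1}b_{j-1}+O(\gamma q_{j+1})$. So $\bar b_{j+1}\le\bar b_j+O(\gamma)$.
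\item If $a_{j+1}\ge2$, group the terms of the sum into consecutive pairs. The paired blocks make up at least half of the length $q_{j+1}$, so $b_{j+1}\le(1-\rho/2)\bar b_j+O(\gamma)$.
\item If $a_{j+1}=a_{j+2}=1$, then $B_{j+2}=(1+e^{2i\theta_{j+1}})B_j+e^{2i\theta_j}B_{j-1}+O(\gamma q_{j+2})$. So $b_{j+2}\le(1-\rho/2)\bar b_j+O(\gamma)$.
\end{itemize}
Together, these give $b_{j+2}\le(1-\rho/4)\bar b_j+O(\gamma)$ in every case, and hence $\bar b_{j+3}\le(1-\rho/4)\bar b_j+O(\gamma)$. Since $\bar b_0\le1/\kappa$, we conclude that
\begin{equation}\label{b_bound}
\bar b_j\le C_0\lambda^j+O(\gamma),\quad j\le k+1,
\end{equation}
where $C_0\ge1/\kappa$ and $\lambda\in(0,1)$ do not depend on $T$.

{\it Step 5: the determinants grow only in the second order.} Let $d_k$ be the supremum of $q_j^{-1}\sqrt{\det Q_j(E')}$ over $0\le j\le k$ and $|E'-E|\le\gamma|\delta_{j-1}|$. Note that $d_0=0$. Let $|E'-E|\le\gamma|\delta_k|$. By \eqref{cf1}, the energies $E'-m\gamma\delta_k$ with $m<a$ are within $\gamma|\delta_{k-1}|$ of $E$. The one with $m=a$ is within $\gamma|\delta_{k-2}|$ of $E$ (for $k=0$, the last block is empty). Moreover, the products \eqref{partial} at the energy $E'$ are also rotations up to $O(\gamma)$, by the same proof.

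Thus, in the basis $Z_k$, a block of length $q\in\{q_k,q_{k-1}\}$ contributes to $Q_{k+1}(E')$ a form with determinant at most $(qd_k)^2$, whose traceless part has norm at most $q(\bar b_k+O(\gamma))$. Half of its trace is therefore at most $q\bigl(d_k^2+(\bar b_k+O(\gamma))^2\bigr)^{1/2}$. Summing over the blocks and using $\sqrt{\det}\le\frac12\tr$, we get
$$
d_{k+1}^2\le d_k^2+(\bar b_k+O(\gamma))^2.
$$
By \eqref{b_bound},
$$
(t_{k+1}/q_{k+1})^2\le d_{k+1}^2+b_{k+1}^2\le\frac{2C_0^2}{1-\lambda^2}+O\bigl((k+1)\gamma^2\bigr).
$$
Choose $T^2=2C_0^2/(1-\lambda^2)+1$. Then (3) holds for $k+1$, as long as $k+1\le c_1\gamma^{-2}$ with $c_1$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_upper}]
Let $K=\lfloor c_1\gamma^{-2}\rfloor\ge2$ and $E\in I_K$. Let $J$ be the open interval with endpoints $\delta_{K-1}$ and $\delta_K$, and let $y\in J\setminus(\Z+\alpha\Z)$. Put $j=K$ if $y$ has the sign of $\delta_{K-1}$, and $j=K-1$ otherwise. Then $y+\delta_j\in J$. By \eqref{cf2}, $\{y+i\alpha\}=\{i\alpha\}+y$ for $0<i<q_j$, so that
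$$
M_{q_j}(y+\alpha,E)=U^\nu A_j(E-\gamma y),\quad\nu\in\{0,\pm1\}.
$$
By \eqref{energy_shift} and \eqref{bases_close}, this matrix has norm $1+O(\gamma)\le e$ in the basis $Z_K$. We can now repeat the argument with $y+\delta_j$ in place of $y$. So the forward orbit of $y$ splits into blocks of length at least $q_{K-1}$, whose transfer matrices have norm at most $e$ in a fixed basis. Since such $y$ form a set of positive measure, $L(E)\le1/q_{K-1}$.
\end{proof}

\section{Proof of Theorem \ref{th_general}}
We may assume $(\F_3)$. Consider the weight
$$
w(x)=\min\Bigl\{1,\ \inf_{y\in(0,1)\setminus\{x\}}\frac{f(y)-f(x)}{y-x}\Bigr\},\quad x\in(0,1).
$$
Since $f$ is monotone, $w$ is measurable, and $w(x)>0$ whenever $f'(x)>0$. So $\Omega=\{w>0\}$ has positive measure, and in case (b) it contains an open interval. By recurrence, we can fix $n_0\ge2$ such that $\Omega\cap(\Omega-n_0\alpha)$ has positive measure.

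Case (b) of the next lemma is a version of the unique continuation principle of \cite{JLS}. The observation that the eigenvectors cannot depend on the phase comes from there.

\begin{lemma}\label{nondegenerate}
For every $E$, there is $n$ such that $D_n>0$ on a set of positive measure.
\end{lemma}

\begin{proof}
In case (a), the eigenvalues of $H_{(0,n_0)}(x)$ are strictly increasing on each of finitely many arcs. So $P_{(0,n_0)}(\cdot,E)$ has finitely many zeros, and the claim follows from \eqref{binet}.

In case (b), suppose that all $D_n$ vanish almost everywhere, and let $J\subset\Omega$ be an open interval. By \eqref{binet}, for $x$ in an invariant set $X$ of full measure, there is a non-trivial solution $\psi_x$ which vanishes at all $j$ with $\{x+j\alpha\}\in J$. It is unique up to a factor. We will show that every $y\in\R/\Z$ has a punctured neighborhood in which the property $\psi_x(0)=0$ does not depend on $x\in X$. This property holds on $J$, so it then holds almost everywhere. By invariance, $\psi_x\equiv0$ for a.e. $x$, which is a contradiction.

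Choose $a<0<b$ with $\{y+a\alpha\},\{y+b\alpha\}\in J$. For $x\in X$ near $y$, the restriction of $\psi_x$ is an eigenvector of $H_{(a,b)}(x)$, with the simple eigenvalue $E$. On each side of $y$, this matrix is non-decreasing in $x$. So the position of $E$ in its ordered spectrum is monotone in $x$, and hence constant in a one-sided neighborhood of $y$. For $x<x'$ in this neighborhood, the eigenvalue in that position is constant along the segment joining the two matrices. By first order perturbation theory, the non-negative matrix $H_{(a,b)}(x')-H_{(a,b)}(x)$ annihilates $\psi_x$. Thus $\psi_x$ and $\psi_{x'}$ are proportional on $[a,b]$.

We obtain two vectors $\psi^\pm$, one for each side of $y$. Letting $x\to y$, we see that they satisfy the same equation at all sites of $(a,b)$, with the possible exception of one site $j_0$. Both vanish at $a$ and $b$. So they are proportional on $[a,j_0]$ and on $[j_0,b]$, and have the same zeros.
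\end{proof}

\begin{proof}[Proof of Theorem \ref{th_general}]
Fix $E$. By \eqref{superadd} and Kingman's theorem, $D_n/n$ converges almost everywhere to $D_\infty=\sup_n\frac1n\int D_n\,dx$. The convergence is also in $L^1$ if $D_\infty<\infty$. By Lemma \ref{nondegenerate}, $D_\infty>0$.

Suppose that $D_\infty<\infty$. Let $n=4q_k$, $\delta=|\delta_{k-1}|$ and $w^{(k)}=\min\{w,w(\cdot+\delta)\}$. Let $v^{(k)}$ stand for either $w^{(k)}$ or $w^{(k)}(\cdot-\delta)$. Then $v^{(k)}\le w$, and $v^{(k)}\to w$ in measure as $k\to\infty$. If $m=m(k)\to\infty$, then \eqref{superadd} and dominated convergence give
$$
\liminf_{k\to\infty}\frac1m\int D_m[v^{(k)}]\,dx\ge\frac1p\int D_p[w]\,dx\quad\text{for every }p.
$$
Since $D_m[v^{(k)}]\le D_m[w]$, it follows that $D_m[v^{(k)}]/m\to D_\infty$ in $L^1$.

Fix $\tau\in(0,1)$, and let $\lambda_1,\lambda_2$ be the eigenvalues of $Q_{[0,\lfloor\tau n\rfloor)}$ relative to $Q_{[0,n)}$, both forms being built from $v^{(k)}$. Applying the above to $[0,n)$ and to its two parts, we see that
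$$
\lambda_1\lambda_2\to\tau^2,\qquad(1-\lambda_1)(1-\lambda_2)\to(1-\tau)^2
$$
in measure. Hence $\lambda_1,\lambda_2\to\tau$. Since $Q_{[0,m)}$ is monotone in $m$, this implies $\ep_n[v^{(k)}]\to0$ in measure. Theorem \ref{th_key} for the weight $w^{(k)}$ then gives $\min\{D_\infty,1\}=0$, a contradiction.

So $D_\infty=\infty$, and $\int\arsinh(D_n/n)\,dx>4\pi+1$ for some $n$. By Fatou's lemma, this inequality persists in a neighborhood of $E$. Theorem \ref{th_gram} with $t=1/n$ gives $L>1/n$ in that neighborhood. Thus $L$ is bounded away from zero on compact sets. Finally, as $|E|\to\infty$, \eqref{binet} shows that $D_{n_0+1}\to\infty$ on $\Omega\cap(\Omega-n_0\alpha)$. By Theorem \ref{th_gram}, $L(E)\to\infty$.
\end{proof}

\begin{remark}\label{rem_generic}
Strict monotonicity and continuity alone do not suffice. Consider the complete metric space of continuous non-decreasing functions on $[0,1]$. Since $L(E)$ is upper semicontinuous under bounded a.e. convergence of $f$, each set $\{f\colon\inf L<\ep\}$ is open. It is also dense. Indeed, any $f$ is uniformly close to a non-constant monotone step function with jumps in $\Z+\alpha\Z$. Such a function generates a quasi-Sturmian potential, for which $L$ vanishes on the spectrum \cite{DL}, and one can smooth its jumps on very short intervals. By Baire's theorem, a generic $f$ in this space is strictly increasing and has $\inf L=0$.
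\end{remark}

\begin{remark}\label{rem_example}
Let $\alpha=\log2/\log24\in(1/5,1/4)$. Let $f$ take the values $-1$, $-1/3$, $1/2$, $5/2$ on $[0,\alpha)$, $[\alpha,2\alpha)$, $[3\alpha,4\alpha)$, $[4\alpha,1)$ respectively, and increase linearly from $-1/3$ to $1/2$ on $[2\alpha,3\alpha)$. For $x\in[0,\alpha)$ and $E=0$, there is a solution with
$$
(\psi(-1),\dots,\psi(4))=(2,-1,-3,0,3,-3/2).
$$
Thus each passage through $[0,4\alpha)$ multiplies the initial data $(2,-1)$ by $3/2$. Each visit to $[4\alpha,1)$ multiplies them by $-1/2$. The growth rate of this solution is $\alpha\log\frac32-(1-4\alpha)\log2=0$, so $L(0)=0$ by Oseledets' theorem.
\end{remark}

\end{document}
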